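\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{algorithm}[theorem]{Algorithm}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VSP}{\mathrm{VSP}}
\title{\textbf{Birational Geometry of Sums of Powers\\ of Ternary Forms}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We determine the Kodaira dimension of the variety of decompositions of a general ternary form of degree $d$ into $r$ powers, for all $d$ and $r$. The answer is governed by the genus $g$ of a plane curve of degree $d$. The variety is of general type for $r<g$, birationally Calabi--Yau for $r=g$, and rationally connected for $r>g$. For odd $d$ and $r=g+1$ it is birational to a moduli space of vector bundles, which extends Hilbert's theorem on quintics. In any fixed number of at least three variables, general type persists until $r$ is asymptotic to the dimension of the space of forms. This disproves a published statement on rational connectedness.
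\end{abstract}

\section{Introduction}

Write $V=\CC[x,y,z]_d$ for the space of ternary forms of degree $d$, and $N=\binom{d+2}{2}$ for its dimension. A {\em decomposition of length $r$} of $f\in V$ is an identity
\begin{equation}\label{eq:dec}
f\,=\,\lambda_1\ell_1^d+\lambda_2\ell_2^d+\cdots+\lambda_r\ell_r^d ,
\end{equation}
where the linear forms $\ell_i$ define $r$ distinct points of $\PP^2$. The {\em variety of sums of powers} $\VSP(f,r)$ is the closure, in the Hilbert scheme of $\PP^2$, of the set of all such configurations. We take $f$ to be general. For $d\geq5$, the Alexander--Hirschowitz Theorem \cite{AH} says that $t$ general double points impose $\min(3t,N)$ conditions on curves of degree $d$. Hence $\VSP(f,r)$ is non-empty precisely when $r\geq R(d)=\lceil N/3\rceil$. For $R(d)\leq r\leq N$ its dimension is $3r-N$, and for $r\geq N$ it is the whole Hilbert scheme.

These varieties are the ambient spaces for all finer questions about decompositions. Micha{\l}ek, Moon, Sturmfels and Ventura \cite{MMSV} describe real decompositions as semialgebraic subsets of them, using the explicit models that exist in low degree. For minimal $r$ and $d=2,3,4$ the models are rational: the del Pezzo threefold $V_5$, the plane, and the Fano threefold $V_{22}$. For $d=5$ we get a point, by Hilbert, and for $d=6$ a K3 surface. See Mukai \cite{Muk1,Muk2} and Ranestad and Schreyer \cite{RS}. One would like to know how this list continues.

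\begin{problem}\label{prob:main}
Locate $\VSP(f,r)$ in the birational classification, for every $d$ and $r$. When can the decompositions of a general form be parametrized by rational functions?
\end{problem}

The closest earlier work is that of Massarenti and Mella \cite{MM}, who proposed rational connectedness as the general pattern. Their Theorem 2 concerns a general form of degree $d$ in $n+1$ variables. It asserts that the components of $\VSP(f,r)$ are rationally connected when
\begin{equation}\label{eq:MM}
r\,\geq\,\frac{\binom{n+d}{n}-1}{k+1}\qquad\hbox{for some $0<k<n$ such that this fraction is an integer.}
\end{equation}
For ternary forms this bound is about $d^2/4$. We shall see that the true threshold is about twice as large. It is the genus
$$ g\,=\,\binom{d-1}{2}\,=\,N-3d $$
of a smooth plane curve of degree $d$.

\begin{theorem}\label{thm:main}
Let $f$ be a general ternary form of degree $d\geq5$, and let $N/3<r\leq N$.
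\begin{itemize}
\item[(i)] If $r<g$ then every component of $\VSP(f,r)$ is of general type.
\item[(ii)] If $r=g$ then every component is birational to a projective variety of dimension $d^2-6d+2$ with canonical singularities and trivial canonical bundle.
\item[(iii)] If $r>g$ then $\VSP(f,r)$ is rationally connected. It is unirational, except possibly when $d$ is even and $r=g+1$.
\end{itemize}
Moreover, $\VSP(f,r)$ is irreducible whenever $r>R(d)$.
\end{theorem}

Table \ref{tab} lists the first cases. Mukai's K3 surface is the first member of an infinite series of Calabi--Yau varieties, one in each degree. Hilbert's theorem also starts a series.

\begin{theorem}\label{thm:odd}
Let $f$ be general of odd degree $d\geq5$. Then $\VSP(f,g+1)$ is birational to the moduli space of stable rank two bundles on $\PP^2$ with $c_1=-1$ and $c_2=(d-3)^2/4$. In particular, it is rational.
\end{theorem}

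\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|c|}
\hline
Ternary forms & $R(d)$ & General type & Calabi--Yau (dimension) & Rationally connected\\ \hline
Quintics & $7$ & -- & -- & $r\geq7$\\ \hline
Sextics & $10$ & -- & $r=10$ \ $(2)$ & $r\geq11$\\ \hline
Septics & $12$ & $13\leq r\leq14$ & $r=15$ \ $(9)$ & $r\geq16$\\ \hline
Octics & $15$ & $16\leq r\leq20$ & $r=21$ \ $(18)$ & $r\geq22$\\ \hline
Nonics & $19$ & $19\leq r\leq27$ & $r=28$ \ $(29)$ & $r\geq29$\\ \hline
\end{tabular}
\caption{The varieties $\VSP(f,r)$ for $d=5,\ldots,9$.}\label{tab}
\end{table}

For $d=2,3,4$ the generic rank exceeds $g$, and all $\VSP(f,r)$ have negative Kodaira dimension. Indeed, fixing the surplus summands covers them by the rational varieties listed above. Our method for proving general type works in any number of variables.

\begin{theorem}\label{thm:higher}
Let $f$ be a general form of degree $d\geq n+2$ in $n+1\geq3$ variables. If $r$ is at least the generic rank and $r\leq\binom{d-1}{n}-n$, then every component of $\VSP(f,r)$ is of general type.
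\end{theorem}

For fixed $n$ and $d\to\infty$, this upper bound is asymptotic to $\binom{n+d}{n}$. Thus the assertion (\ref{eq:MM}) fails for every $n\geq2$; see Example \ref{ex:MM}. Our results are about the complex varieties. Remark \ref{rem:real} explains what they mean for real decompositions, but the questions on typical real ranks in \cite{MMSV} are not settled here.

We now fix notation. Let $S=\bigoplus_j S_j$ be the coordinate ring of the plane of linear forms. It acts on forms by differentiation, and we normalize the pairing of $V$ with $S_d$ so that $\langle\ell^d,G\rangle=G(\ell)$. For a subscheme $Z\subset\PP^2$, its {\em span} $\langle Z\rangle\subset V$ is the annihilator of $I(Z)_d$. Let $U_r$ be the variety of sets of $r$ points that impose independent conditions on $S_d$, and put
$$ \mathcal I_r\,=\,\{(Z,f)\in U_r\times V\,:\,f\in\langle Z\rangle\}. $$
This is a vector bundle of rank $r$ over $U_r$. Its fiber over a general $f\in V$ is a smooth dense open subset $\VSP^\circ(f,r)$ of $\VSP(f,r)$. Since $\mathcal I_r$ is irreducible, any given dense open subset of it meets every component of a general fiber. In other words, a general decomposition of a general form has general points and general coefficients. We use this throughout.

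\begin{proposition}\label{prop:irr}
If $r>R(d)$ and $f$ is general then $\VSP(f,r)$ is irreducible.
\end{proposition}

\begin{proof}
Consider $\Phi_r:(\CC^3)^r\to V$, $(\ell_i)\mapsto\sum\ell_i^d$. Let $V_r\to V$ be the normalization of $V$ in the algebraic closure of $\CC(V)$ in the function field of $(\CC^3)^r$. Then $\Phi_r$ factors through $V_r$, and it suffices to show $V_r=V$. Otherwise, since $V$ is smooth and simply connected, $V_r\to V$ is branched along some irreducible hypersurface $\Delta$.

Fix $\ell_r=\ell$. The map $\Phi_{r-1}+\ell^d$ is dominant and factors through $V_r$. Hence the translate of the cover $V_{r-1}\to V$ by $\ell^d$ factors through $V_r$. So $\Delta-\ell^d$ lies in the branch locus of $V_{r-1}\to V$, for every $\ell$. The union of these translates is irreducible and contains $\Delta$. Therefore $\Delta-\ell^d=\Delta$ for all $\ell$. This is impossible, because the powers $\ell^d$ generate the group $V$.
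\end{proof}

The paper is organized by increasing length. Section 2 treats $r<g$ and proves Theorem \ref{thm:higher}. Section 3 treats $r=g$. In Section 4 we parametrize longer decompositions by vector bundles, and we prove Theorem \ref{thm:odd}. Section 5 covers the remaining case, $r=g+1$ in even degree.

\section{General Type}

It costs nothing to work in greater generality. Let $X$ be a smooth projective variety of dimension $n\geq2$ such that $-K_X$ is globally generated. Let $L$ be very ample, and put $V=H^0(L)^*$ and $N=\dim V$. Assume that the $r$th secant variety of $X$ fills $\PP(V)$, with $r\leq N$. We define $U_r$, $\mathcal I_r$ and $\VSP_X(f,r)$ as before, and we regard $U_r$ as an open subset of the symmetric product $X^{(r)}$.

Choose a resolution of singularities $\pi:Y\to X^{(r)}$ which is an isomorphism over $U_r$, and on which the map $Z\mapsto H^0(I_Z\otimes L)$ to the Grassmannian becomes a morphism. We get an exact sequence of vector bundles on the smooth projective variety $Y$,
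$$ 0\longrightarrow\mathcal K\longrightarrow H^0(L)\otimes\OO_Y\longrightarrow\mathcal Q\longrightarrow0,\qquad {\rm rank}\,\mathcal Q=r. $$
Each $f\in V$ gives a section of $\mathcal K^*$, and these sections generate $\mathcal K^*$. Let $W_f\subset Y$ be the zero scheme. For general $f$, it is smooth of pure codimension $N-r$, by Bertini's Theorem. The union of all $W_f\times\{f\}$ is a vector bundle over $Y$, so every component of a general $W_f$ meets $U_r$. Thus $W_f$ is a smooth compactification of $\VSP^\circ_X(f,r)$, and adjunction gives
\begin{equation}\label{eq:adj}
K_{W_f}\,=\,(K_Y+\det\mathcal Q)|_{W_f}.
\end{equation}
Adjunction for zero loci is also how the canonical class is found in the low degree examples \cite{Muk2,RS}. In our case the model $Y$ is not explicit, and $\det\mathcal Q$ has unknown negative contributions from the exceptional divisors. The next proposition shows that we need not know them.

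Let $\widetilde U_r\subset X^r$ be the preimage of $U_r$. The pullback of $K_Y+\det\mathcal Q$ to $\widetilde U_r$ is the exterior tensor product of $r$ copies of $K_X+L$. Set $\epsilon=1$ if $n$ is even and $\epsilon=2$ if $n$ is odd.

\begin{proposition}\label{prop:forms}
Let $\sigma_1,\ldots,\sigma_r\in H^0(K_X+L)$. Then $\det\bigl(\sigma_a(p_i)\bigr)^\epsilon$ descends from $\widetilde U_r$ to $U_r$, and it extends to a regular section of $\epsilon(K_Y+\det\mathcal Q)$ on all of $Y$.
\end{proposition}

\begin{proof}
Fix $y\in Y$. Choose $\tau\in H^0(-K_X)$ that vanishes at no point of the cycle $\pi(y)$, and let $X_\tau$ be the complement of its zeros. On $\widetilde U_r\cap X_\tau^r$ we have
$$ \det\bigl(\sigma_a(p_i)\bigr)\,=\,\det\bigl((\tau\sigma_a)(p_i)\bigr)\cdot\frac{1}{\tau(p_1)\cdots\tau(p_r)}. $$
The $\tau\sigma_a$ are global sections of $L$. So the first factor is the pullback of a global section of $\det\mathcal Q$, namely the image of $\tau\sigma_1\wedge\cdots\wedge\tau\sigma_r$.

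The second factor is a regular form of top degree on $X_\tau^r$. A transposition multiplies it by $(-1)^n$, so its $\epsilon$th power is invariant. A non-trivial permutation with cycle lengths $c_j$ acts on $(\CC^n)^r$ with age $\frac n2\sum_j(c_j-1)\geq1$, and it is not a reflection. By the Reid--Tai criterion \cite{Rei}, the quotient $X_\tau^{(r)}$ has canonical singularities. Hence our invariant form is regular on $\pi^{-1}(X_\tau^{(r)})$, which is a neighborhood of $y$.
\end{proof}

For a general configuration and $r\leq h^0(K_X+L)$, some determinant in Proposition \ref{prop:forms} is non-zero. For $X=\PP^2$ and $L=\OO(d)$ we have $H^0(K_X+L)=S_{d-3}$, which has dimension $g$. From (\ref{eq:adj}) we conclude:
\begin{equation}\label{eq:pg}
\hbox{\em if $r\leq g$ then every component of $W_f$ has a non-zero holomorphic form of top degree.}
\end{equation}
In particular, these components are not uniruled.

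\begin{theorem}\label{thm:X}
Suppose that $K_X+L$ is very ample and $r\leq h^0(K_X+L)-n$. Then every component of $\VSP_X(f,r)$ is of general type, for general $f$.
\end{theorem}

\begin{proof}
Embed $X$ by $K_X+L$, and let $\varphi$ send a configuration to its linear span in this embedding. The determinants in Proposition \ref{prop:forms} are the Pl\"ucker coordinates of $\varphi$. So it suffices to show that $\varphi$ is generically finite on $U_r$; then the same holds on each component of a general $W_f$. A general linear space of codimension $n$ meets $X$ in a finite set that spans it. This set contains $r$ independent points, and their span meets $X$ in a finite set. Hence $\varphi$, as a rational map on $X^{(r)}$, has a finite non-empty fiber.
\end{proof}

Taking $X=\PP^n$ proves Theorem \ref{thm:higher}. It also proves Theorem \ref{thm:main}(i) for $r\leq g-2$.

\begin{example}\label{ex:MM}\rm
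For ternary nonics we have $N=55$, so (\ref{eq:MM}) with $k=1$ would give rational connectedness for $r\geq27$. But $g=28$, and $\VSP(f,27)$ and $\VSP(f,28)$ are not even uniruled, by (\ref{eq:pg}). For any $n\geq2$, let $d$ be a large power of two. Then $\binom{n+d}{n}$ is odd, and $r=\frac12\bigl(\binom{n+d}{n}-1\bigr)$ satisfies (\ref{eq:MM}). By Theorem \ref{thm:higher}, the positive-dimensional variety $\VSP(f,r)$ is of general type. \hfill$\diamondsuit$
\end{example}

We return to the plane. For $r=g-1$ the map $\varphi$ has large fibers, and we need to understand them. The following observation will be used again in Section 5.

\begin{lemma}\label{lem:linear}
Let $C\subset\PP^2$ be a smooth curve, $f\in\langle C\rangle$, and $A$ a line bundle on $C$. The divisors $D\in|A|$ with $f\in\langle D\rangle$ form a linear system.
\end{lemma}

\begin{proof}
We view $f$ as a functional on $H^0(\OO_C(d))$. For $D={\rm div}(a)$, the condition says that $f$ vanishes on $a\cdot H^0(\OO_C(d)\otimes A^{-1})$. This is linear in $a$.
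\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i) for $r=g-1$]
Here $d\geq7$ and $r>R(d)$, so $W_f$ is irreducible. The varieties $W_f$ form a smooth projective family over an open subset of $V$. By semicontinuity of plurigenera, we may assume that $f$ is very general.

The map $\varphi$ sends $Z$ to the unique curve $C$ of degree $d-3$ through $Z$. Let $W$ be a smooth model of $W_f$ on which $\varphi$ is a morphism. By Proposition \ref{prop:forms}, the class $K_W-\varphi^*\OO(1)$ is effective. We claim that a component $F$ of a very general fiber of $\varphi$ is of general type. Granting this, $K_W+t\varphi^*\OO(1)$ is big for $t\gg0$. Then $(1+t)K_W$ is big as well, and we are done.

The curve $C$ corresponding to $F$ is a very general plane curve of degree $d-3\geq4$. Its genus is $g'=\binom{d-4}{2}$, and its Jacobian is simple \cite{CG}. The span $\langle C\rangle$ has dimension $N-10$. The pairs $(Z,f)\in\mathcal I_r$ with $Z\subset C$ form a variety of dimension $2r$. It dominates $\langle C\rangle$, since secant varieties of curves have the expected dimension. Hence
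$$ \dim F\,=\,2(g-1)-(N-10)\,=\,g'-1. $$
Consider the Abel--Jacobi map $F\dashrightarrow{\rm Pic}^r(C)$. If its general fiber had positive dimension, then Lemma \ref{lem:linear} would give a rational curve through a very general point of $W$, contrary to (\ref{eq:pg}). So $F$ is generically finite over a proper subvariety of a simple abelian variety. Such a subvariety has finite stabilizer, and is therefore of general type by Ueno's Theorem \cite[Theorem 10.9]{Uen}. This proves the claim.
\end{proof}

\section{Calabi--Yau Varieties}

Let $r=g$ and $d\geq6$. By (\ref{eq:pg}) we have a holomorphic form, and we now look for a model on which it has no zeros. A general set $Z$ of $g$ points has a linear Hilbert--Burch resolution
\begin{equation}\label{eq:HB}
0\longrightarrow S(-d+1)^{d-2}\stackrel{T}{\longrightarrow}S(-d+2)^{d-1}\longrightarrow I(Z)\longrightarrow0.
\end{equation}
Such matrices also describe the decompositions in \cite{MMSV,RS}. We regard $T$ as a linear map $A\to B\otimes S_1$, where $\dim A=d-2$ and $\dim B=d-1$. It is {\em stable} if
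\begin{equation}\label{eq:stable}
T(A')\subseteq B'\otimes S_1\ \hbox{ and }\ A'\neq0\quad\hbox{imply}\quad\dim B'>\dim A'.
\end{equation}
The matrix in (\ref{eq:HB}) is stable, since otherwise its maximal minors would vanish or have a common factor. The stable maps, up to ${\rm GL}(A)\times{\rm GL}(B)$, form a smooth projective variety $M$, the {\em Kronecker moduli space} \cite{Dre,Kin}. It carries universal bundles $\mathcal A$ and $\mathcal B$. By (\ref{eq:HB}), it has a dense open subset in common with $U_g$. The tangent bundle has the resolution
$$ 0\to\OO_M\to{\rm End}\,\mathcal A\oplus{\rm End}\,\mathcal B\to{\rm Hom}(\mathcal A,\mathcal B)\otimes S_1\to T_M\to0. $$
Writing $a=\det\mathcal A$ and $b=\det\mathcal B$ additively, we find $K_M=3(d-1)a-3(d-2)b$.

\begin{lemma}\label{lem:syz}
The map $\mathcal A\otimes S_1\to\mathcal B\otimes S_2$ induced by $T$ is injective at every point of $M$.
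\end{lemma}

\begin{proof}
Suppose that $\sum_{i=1}^ku_i\otimes x_i$ is in the kernel, where $1\leq k\leq3$, the $u_i$ are independent, and $x_1,x_2,x_3$ is a basis of $S_1$. Write $T(u_i)=\sum_jw_{ij}\otimes x_j$. From $\sum w_{ij}x_ix_j=0$ we get $w_{ij}=0$ for $j>k$ and $w_{ij}=-w_{ji}$ for $j\leq k$. So the $w_{ij}$ span a space of dimension at most $\binom k2\leq k$. This contradicts (\ref{eq:stable}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
By Lemma \ref{lem:syz}, the cokernel of $\mathcal A\otimes S_1\to\mathcal B\otimes S_2$ is a vector bundle of rank $3d$. Let $\mathcal F$ be its twist by $a-b$. Then
$$ \det\mathcal F\,=\,6b-3a+3d(a-b)\,=\,K_M. $$
The maximal minors of $T$ define a map $\mathcal F\to S_d\otimes\OO_M$. On the common open subset of $M$ and $U_g$, this identifies the fiber of $\mathcal F$ with $I(Z)_d$. Hence $f$ defines a section $s$ of $\mathcal F^*$ whose zero scheme agrees there with $\VSP^\circ(f,g)$.

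Let $W\subset M$ be the closure of a component, and let $\nu:W'\to W$ be its normalization. The zero scheme of $s$ may have other components, of larger dimension, so we replace adjunction by duality. The Koszul complex of $s$ maps to $\OO_W$. Applying $R\mathcal Hom(-,\omega_M)$, taking cohomology in degree $3d$, and restricting to $W$, we obtain a map
$$ \omega_W=\mathcal Ext^{3d}(\OO_W,\omega_M)\,\longrightarrow\,(\omega_M\otimes\det\mathcal F^*)|_W\simeq\OO_W. $$
It is an isomorphism at the general point of $W$, where the Koszul complex resolves $\OO_W$. Compose it with the trace $\nu_*\omega_{W'}\to\omega_W$ and the inclusion $\OO_W\subseteq\nu_*\OO_{W'}$. The result is a non-zero $\OO_W$-linear map between torsion-free $\OO_{W'}$-modules of rank one. It is therefore an injective $\OO_{W'}$-linear map $\omega_{W'}\to\OO_{W'}$.

By (\ref{eq:pg}), a resolution of $W'$ has a non-zero holomorphic form $\Omega$ of top degree. This is a global section of $\omega_{W'}$, and its image in $H^0(\OO_{W'})$ is a non-zero constant. Hence $\omega_{W'}\simeq\OO_{W'}$, with generator $\Omega$. Since this generator is regular on a resolution, the singularities of $W'$ are canonical.
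\end{proof}

\section{Vector Bundles}

For $r>g$ the determinants of Section 2 vanish identically. The dependence that causes this gives rise to a vector bundle. Let $Z\in U_r$. By the Serre construction \cite[Theorem 5.1.1]{HL}, there is an extension
\begin{equation}\label{eq:serre}
0\longrightarrow\OO\stackrel{s}{\longrightarrow}E\longrightarrow I_Z(d)\longrightarrow0
\end{equation}
with $E$ locally free if and only if every curve of degree $d-3$ through all but one point of $Z$ contains $Z$. For $r>g$ general points there are no such curves, so this condition holds. The extensions are then classified by the vector space $H^1(I_Z(d-3))^*$ of dimension $r-g$.

We identify $\det E$ with $\OO(d)$ so that the second map in (\ref{eq:serre}) is $u\mapsto s\wedge u$. Thus
$$ I(Z)_d=s\wedge H^0(E)\qquad\hbox{and}\qquad h^0(E)=N-r+1. $$
Every $f\in V$ defines a skew-symmetric form on $H^0(E)$, namely
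$$ \beta_f(u,v)\,=\,\langle f,u\wedge v\rangle. $$
Such forms were introduced by Landsberg and Ottaviani \cite{LO} to find equations of secant varieties. Oeding and Ottaviani \cite{OO} used their kernels, for a fixed homogeneous bundle, to compute decompositions. Here we let the bundle vary. The basic fact is
\begin{equation}\label{eq:ker}
f\in\langle Z\rangle\quad\Longleftrightarrow\quad s\in\ker\beta_f.
\end{equation}
The same holds for any other section of $E$ with finite zero scheme, since its Koszul complex again has the form (\ref{eq:serre}).

\begin{lemma}\label{lem:corank}
Let $N-r=2t$ with $t\leq r$, and let $Z=\{p_1,\ldots,p_r\}$ and $E$ be as in {\rm(\ref{eq:serre})}. Suppose that no curve of degree $d$ through $Z$ is singular at $p_1,\ldots,p_t$. Then $\ker\beta_f=\CC s$ for general $f\in\langle p_1,\ldots,p_m\rangle$, whenever $t\leq m\leq r$.
\end{lemma}

\begin{proof}
The two components of $s$ are local coordinates at $p_i$. So $s\wedge u$ is singular at $p_i$ if and only if $u(p_i)=0$. By hypothesis, the evaluation map $H^0(E)/\CC s\to E_{p_1}\oplus\cdots\oplus E_{p_t}$ is injective. Both sides have dimension $2t$, so it is bijective. For $f=\ell_1^d+\cdots+\ell_t^d$, it identifies $\beta_f$ with the orthogonal sum of the determinant forms on the $E_{p_i}$. This is non-degenerate, and non-degeneracy is an open condition on $f\in\langle Z\rangle$.
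\end{proof}

\begin{lemma}\label{lem:retract}
Let $N-r$ be even. Consider a family of locally free extensions {\rm(\ref{eq:serre})}, with zero sets $Z_\theta\in U_r$, over an irreducible variety $\Theta$. Suppose that $f_0\in\langle Z_{\theta_0}\rangle$ and that $\beta_{f_0}$ has corank one on $H^0(E_{\theta_0})$. Then the zeros of the kernel of $\beta_f$ define a rational map $\rho:\Theta\times V\dashrightarrow U_r$, regular at $(\theta_0,f_0)$. Near that point we have $f\in\langle\rho(\theta,f)\rangle$, and $\rho(\theta,f)=Z_\theta$ whenever $f\in\langle Z_\theta\rangle$.
\end{lemma}

\begin{proof}
The spaces $H^0(E_\theta)$ form a vector bundle of odd rank. Hence $\beta_f$ always has a kernel, and this kernel is a line bundle near $(\theta_0,f_0)$. At that point its zero scheme is $Z_{\theta_0}$. So the nearby zero schemes are also reduced and lie in $U_r$. Both assertions follow from (\ref{eq:ker}).
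\end{proof}

\begin{proposition}\label{prop:unirat}
Let $d\geq5$ and $g<r\leq N$. Suppose that $d$ is odd or $r\geq g+2$. Then $\VSP(f,r)$ is irreducible and unirational for general $f$.
\end{proposition}

\begin{proof}
Note that $g+1\geq R(d)$. Suppose first that $N-r=2t$ is even. Let $\Theta$ parametrize general ordered $r$-tuples together with a locally free extension (\ref{eq:serre}). This is an open subset of a vector bundle over an open subset of $(\PP^2)^r$, so it is rational. From $3r\geq N$ we get $t\leq r$ and $3t\leq N$. By \cite{AH}, $t$ general double points and $r-t$ general simple points impose $2t+r=N$ independent conditions. Hence Lemmas \ref{lem:corank} and \ref{lem:retract} apply at a general pair $(\theta,f)$ with $f\in\langle Z_\theta\rangle$. These pairs dominate $\mathcal I_r$. Thus, for general $f$, the map
\begin{equation}\label{eq:param}
\rho(\,\cdot\,,f)\,:\,\Theta\dashrightarrow\VSP(f,r)
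\end{equation}
contains a general point of every component in its image.

If $N-r$ is odd then $r\geq g+2$, because $N-(g+1)=3d-1$ is even for odd $d$. So the map $\rho$ exists for length $r-1$. We split off one summand, as in \cite{MM}. The map $(\theta,\ell)\mapsto\rho(\theta,f-\ell^d)\cup\{[\ell]\}$ from $\Theta\times\CC^3$ to $\VSP(f,r)$ is dominant for the same reason.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
For $r=g+1$, a general $Z$ determines the bundle $E$ in (\ref{eq:serre}). We have $H^0(E(-3))=0$ and $(d+1)/2\geq3$. Hence $E(-\frac{d+1}{2})$ is stable, with Chern classes
$$ c_1=-1\qquad\hbox{and}\qquad c_2=g+1-\frac{d^2-1}{4}=\frac{(d-3)^2}{4}. $$
The moduli space of such bundles is irreducible and rational of dimension $4c_2-4$, by \cite{ES,Hul}. This number equals $d^2-6d+5=3r-N$. The map $Z\mapsto E$ is injective on a dense open subset of $\VSP(f,r)$, since $Z$ is recovered from the kernel of $\beta_f$, by Lemma \ref{lem:corank}. So it is birational.
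\end{proof}

The inverse map can be computed by linear algebra.

\begin{algorithm}\label{alg}
\underline{\rm Input}: A general ternary form $f$ of odd degree $d\geq5$.\\ \underline{\rm Output}: A general decomposition {\rm(\ref{eq:dec})} of length $g+1$.
\begin{enumerate}
\item Choose a general $(d-2)\times(d-4)$ matrix $T$ with entries in $S_1$.
\item On column vectors $u,v\in(S_2)^{d-2}$, form $\beta(u,v)=\langle f,\det(T\,|\,u\,|\,v)\rangle$.
\item Find $s\in\ker\beta$ that is not in $T\cdot(S_1)^{d-4}$.
\item The maximal minors of $(T\,|\,s)$ define the points $[\ell_i]$. Solve {\rm(\ref{eq:dec})} for the $\lambda_i$.
\end{enumerate}
\end{algorithm}

To see that this is correct, let $E$ be the cokernel of $T:\OO(1)^{d-4}\to\OO(2)^{d-2}$. It is a rank two bundle with $c_1=d$, and $E(-3)$ has no cohomology. So $E$ is stable and $c_2(E)=g+1$. Since $E$ determines $T$ up to change of bases, these bundles depend on $3(d-2)(d-4)-(d-2)^2-(d-4)^2+1=d^2-6d+5$ parameters. They are thus dense in the moduli space. Finally, $\beta$ induces $\beta_f$ on $H^0(E)=(S_2)^{d-2}/\,T\cdot(S_1)^{d-4}$.

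\begin{example}\rm
For quintics, $T$ is the column of the three coordinates, and there is nothing to choose. Algorithm \ref{alg} then reduces to the method of \cite{OO} for Hilbert's unique decomposition, and $(T\,|\,s)$ is the Hilbert--Burch matrix in \cite[\S5]{MMSV}. For septics, the $5\times3$ matrices $T$ parametrize the $12$-dimensional variety $\VSP(f,16)$. By Theorem \ref{thm:main}, no rational parametrization exists for $\VSP(f,15)$. \hfill$\diamondsuit$
\end{example}

\section{Rational Curves in Even Degree}

One case of Theorem \ref{thm:main} remains. When $d$ is even and $r=g+1$, the space $H^0(E)$ has even dimension $3d$, and $\beta_f$ need not have a kernel. However, a non-zero kernel now has dimension at least two. So each general decomposition moves in a pencil.

\begin{proposition}\label{prop:even}
If $f$ is general of even degree $d\geq6$ then $\VSP(f,g+1)$ is rationally connected.
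\end{proposition}

\begin{proof}
Let $W=W_f$ be the smooth compactification of $\VSP^\circ(f,g+1)$ from Section 2. It is irreducible because $g\geq R(d)$. We call two points of $W$ {\em equivalent} if they are joined by a chain of rational curves. Let $\mu:W\dashrightarrow B$ be the maximal rationally connected fibration \cite[\S IV.5]{Kol}. Its very general fibers are equivalence classes, and $B$ is either a point or not uniruled \cite{GHS}. We must show that $B$ is a point.

\smallskip
{\em Step 1: Removing a summand.} Fix a component $K$ of $\VSP^\circ(f,g)$. Let $\Lambda\subset W$ be the closure of the set of configurations $Z'\cup\{p\}\in U_{g+1}$ with $Z'\in K$. For a general such configuration, $p$ is the only point whose coefficient in (\ref{eq:dec}) is zero. So $\Lambda$ is birational to $K\times\PP^2$, and it is a divisor in $W$.

Let $Z=Z'\cup\{p\}$ be a very general point of $\Lambda$, with $E$ and $s$ as in (\ref{eq:serre}). By (\ref{eq:ker}) and parity, $\ker\beta_f$ contains a section $u\notin\CC s$. The zero schemes of the sections $s+tu$ trace out a rational curve in $W$ through $Z$. Suppose that it lies in $\Lambda$. Its projection to $K$ is constant, since $K$ is not uniruled by (\ref{eq:pg}). Hence $u$ vanishes on $Z'$. Then $s\wedge u$ is a non-zero form of degree $d$ that is singular at $g\geq R(d)$ general points, contrary to \cite{AH}.

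It follows that the spaces $\PP(\ker\beta_f)$, for $Z$ in a dense open subset of $\Lambda$, sweep out an irreducible variety whose closure strictly contains $\Lambda$. That closure is $W$. So a general point of $W$ is equivalent to a general point of $\Lambda$. For fixed $Z'$, all configurations $Z'\cup\{p\}$ in $U_{g+1}$ are equivalent, since $p$ ranges over an open subset of $\PP^2$. We write $[Z']$ for their class. We have shown that $Z'\mapsto\mu([Z'])$ is a dominant rational map $K\dashrightarrow B$.

\smallskip
{\em Step 2: The case $d\geq8$.} Let $\Theta$ be the irreducible variety of sets of $g$ general points on a smooth curve $C$ of degree $d-3$. We claim that $\Theta$ is unirational. Put $m=g-(d-3)$. This number is less than $g$, and it is at least the genus $\binom{d-4}{2}$ of $C$. Choose a general $m$-tuple $D$ in $\PP^2$, then a curve $C$ through $D$, and then a divisor in $|\OO_C(1)(D)|$. These choices form a tower of projective bundles over a rational base, up to birational equivalence. The tower dominates $\Theta$ because $C^m\to{\rm Pic}^m(C)$ is surjective. This proves the claim.

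Any $g-1$ points of a general $Z_0\in\Theta$ lie on no curve of degree $d-3$ other than $C$. Hence $Z_0$ has a locally free extension (\ref{eq:serre}), unique up to scaling.

Now let $Z'=\{p_1,\ldots,p_g\}$ be general in $K$, and write $f=f_0+\ell^d$, where $[\ell]=p_g$ and $f_0\in\langle p_1,\ldots,p_{g-1}\rangle$. Let $C$ be the smooth curve of degree $d-3$ through $p_1,\ldots,p_{g-1}$, and let $p$ be a general point of $C$. Then $Z_0=\{p_1,\ldots,p_{g-1},p\}$ is a general member of $\Theta$. Put $t=3d/2$, so that $N-g=2t$ and $12\leq t\leq g-1$. By \cite{AH}, there is a unique curve $\Gamma$ of degree $d$ through $p_1,\ldots,p_{g-1}$ that is singular at $p_1,\ldots,p_t$. If $\Gamma$ contained $C$ then the residual cubic would pass through $t\geq12$ general points. So $C\not\subset\Gamma$, and $p\notin\Gamma$. This shows that $Z_0\in U_g$ and that $Z_0$ satisfies the hypothesis of Lemma \ref{lem:corank}. Hence $\beta_{f_0}$ has corank one, and Lemma \ref{lem:retract} applies at $(Z_0,f_0)$. Also $Z_0\cup\{p_g\}\in U_{g+1}$, as $p_g$ is general. Therefore the rational map
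$$ \psi:\Theta\times\CC^3\dashrightarrow W,\qquad(\theta,\ell')\,\mapsto\,\rho\bigl(\theta,f-(\ell')^d\bigr)\cup\{[\ell']\} $$
is regular at $(Z_0,\ell)$, where it takes the value $Z'\cup\{p\}$. The map $\psi$ does not depend on $Z'$. The closure of its image is unirational, so it lies in a single equivalence class. Thus $[Z']$ is the same for all general $Z'$, and $B$ is a point.

\smallskip
{\em Step 3: The case $d=6$.} Here $g=10$. We claim that two general members $Z',Z''$ of $K$ that share a point $q=[\ell]$ have the same class. Let $C$ be the smooth cubic through $Z'\backslash\{q\}$. Differentiating $f$ by $C$ gives a non-zero multiple of $\ell^3$. The catalecticant map $S_3\to\CC[x,y,z]_3$ of $f$ is bijective. So $q$ determines $C$, and then also the coefficient $\lambda$ of $\ell^6$. Thus $D'=Z'\backslash\{q\}$ and $D''=Z''\backslash\{q\}$ lie on the same cubic, and both spans contain $f-\lambda\ell^6$.

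For general $p'\in C$ there is a point $p''\in C$, again general, such that $D'+p'$ and $D''+p''$ are linearly equivalent. Ten distinct points of $C$, together with $q\notin C$, impose independent conditions on sextics. By Lemma \ref{lem:linear}, a pencil on $C$ therefore joins $Z'\cup\{p'\}$ to $Z''\cup\{p''\}$ in $W$. This proves the claim.

Let $K^+$ be a component of $\{(Z',q):Z'\in K,\ q\in Z'\}$. The projection $K^+\to\PP^2$ is dominant, because nine general double points and one simple point impose $28$ independent conditions on sextics. By the claim, the dominant map $K^+\dashrightarrow B$ factors through $\PP^2$. So $B$ is unirational, and hence a point.
\end{proof}

Propositions \ref{prop:unirat} and \ref{prop:even} give part (iii) of Theorem \ref{thm:main}, whose proof is now complete.

\begin{remark}\label{rem:real}\rm
Let $f$ be a general real form. Extending the notation of \cite{MMSV}, let ${\rm SSP}(f,r)_{\mathbb R}$ be the set of $Z\in\VSP^\circ(f,r)$ all of whose points are real. It is open in the real locus of this smooth variety. If $N/3<r\leq g$ then no non-empty open part of it lies in the image of a rational map from an affine space, by (\ref{eq:pg}). If $r>g$ and $N-r$ is even then (\ref{eq:param}) is defined over $\mathbb R$, and every general real decomposition is the image of a real point of $\Theta$. Thus the genus also marks the length beyond which real decompositions admit rational formulas.
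\end{remark}

In four or more variables we do not know where general type stops. The Serre construction has no analogue for points of codimension three, so the bound in Theorem \ref{thm:higher} may be far from sharp in its lower order terms.

\begin{problem}
Fix $n\geq3$ and let $d$ be large. Is $\VSP(f,r)$ of general type for every $r$ from the generic rank up to $\binom{n+d}{n}-1$?
\end{problem}

\end{document}
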